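\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{The Set of Finitely Generated Groups that Act Faithfully on the Disc is Not Borel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
{\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}}

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\homeo}{\operatorname{Homeo}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Wr}{\mathbin{\mathrm{Wr}}}
\newcommand{\HI}{\homeo(I;\partial I)}
\newcommand{\HD}{\homeo(I^2;\partial I^2)}
\newcommand{\HB}{\homeo(I^3;\partial I^3)}
\newcommand{\HN}{\homeo(I^n;\partial I^n)}
\newcommand{\An}[1]{\left\langle #1 \right\rangle}

\begin{document}
\maketitle

\begin{abstract}
A countable group embeds in $\HI$ exactly when it is left-orderable. We show that there is no criterion of this kind in dimension two. The set of $2$-generator marked groups that embed in $\HD$ is complete analytic, and so is not Borel. The same holds for the homeomorphism group of every surface of finite type. We also construct a countable group that does not embed in $\HD$ although all its finitely generated subgroups do, and a finitely generated subgroup of $\HB$ that does not embed in $\HD$. The proofs rest on a rigidity theorem for the actions on the sphere of a countable group of periodic homeomorphisms.
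\end{abstract}

\section{Introduction}

\begin{defn}
A \emph{marked group} is a group with an ordered pair of generators. Identified with the normal subgroups of the free group of rank two, the marked groups form a compact metrisable space. A subset of this space is \emph{complete analytic} if it is analytic and every analytic subset of a Polish space is its preimage under some Borel map.
\end{defn}

A complete analytic set is not Borel (see \cite{Kechris}). We write $\homeo(M;S)$ for the group of homeomorphisms of $M$ that fix $S$ pointwise. A surface has \emph{finite type} if it is connected and its fundamental group is finitely generated. It may have boundary, and need not be compact or orientable.

A countable group embeds in $\HI$ if and only if it is left-orderable (see \cite{DNR}). This condition is closed in the space of marked groups and can be checked on finitely generated subgroups. Fisher and Silberman \cite{FS} and Mann and Rosendal \cite{MR} drew attention to how little is known about which torsion-free groups act in higher dimensions. Answering a question discussed by Calegari \cite{Calegari} and Navas \cite[Question 9]{Navas}, Hyde \cite{Hyde} found a finitely generated subgroup of $\HD$ that is not left-orderable. This leaves the problem of what replaces left-orderability in dimension two.

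Our main theorem says that nothing does.

\begin{thm}\label{thm:main}
If $M$ is a surface of finite type and $S$ is a proper closed subset of $M$ then the set of marked groups that embed in $\homeo(M;S)$ is complete analytic.
\end{thm}
\begin{proof}
The set is analytic, being the image of the Polish space $\homeo(M;S)^2$ under the Borel map sending a pair to its set of relations. The trees on $\mathbb{N}$ that have an infinite branch form a complete analytic set \cite[Section 27]{Kechris}. Theorem \ref{thm:trees} below gives a Borel map $T\mapsto H_T$ from trees to marked groups. If $T$ has an infinite branch then $H_T$ embeds in $\HD$, and so in $\homeo(M;S)$. Otherwise $H_T$ does not act faithfully on $M$.
\end{proof}

Any condition built from group equations using negation, quantifiers over elements, and countable conjunctions and disjunctions defines a Borel set of marked groups. So no such condition characterises the finitely generated groups that act faithfully on the disc, the plane, or a given closed surface. The proof shows more: any such condition that holds for all finitely generated subgroups of $\HD$ also holds for some group with no faithful action on any surface of finite type.

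The same methods give the following. Its first part is the next case of Hyde's result that finitely generated subgroups distinguish $\HD$ from $\HI$.

\begin{thm}\label{thm:two}
There are groups of each of the following kinds that do not act faithfully on any surface of finite type.
\begin{enumerate}
\item \label{two:ball} A $2$-generator subgroup of $\HB$.
\item \label{two:local} A countable group all of whose finitely generated subgroups embed in $\HD$.
\end{enumerate}
\end{thm}

Both theorems depend on Theorem \ref{thm:rigid}. It provides a countable group of $\Zz^2$-periodic homeomorphisms of the plane all of whose actions on the sphere are, on each component of their support, semi-conjugate to the given action on the plane or on a quotient cylinder. The closest earlier result is the classification by Chen and Mann \cite{CM} of actions of the full group $\homeo_0(M)$ on manifolds of dimension at most $\dim M$. Their proof uses automatic continuity, which is not available for countable groups. We use Hyde's theorem in its place. It supplies groups with no action on the circle, and we show that the supports of commuting groups of this kind are nested, as they are in dimension one.

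The subsequent arguments with maximal components are modelled on arguments for actions on the line, as in \cite{MBT} and \cite{BMRT}. The use of periodic homeomorphisms, and of shears in two directions whose products are translations, comes from \cite{Hyde}. Coding trees by divisibility in abelian groups is a standard device (see \cite{DM}). Our arguments concern actions on surfaces only.

Section \ref{sec:gen} contains the general tools. Section \ref{sec:rigid} proves the rigidity theorem, and Section \ref{sec:disc} uses it to build the groups $H_T$.

\section{General Approach}\label{sec:gen}

Groups act on the left, by homeomorphisms when the set acted on is a space, and not necessarily faithfully. We write $[a,b]=aba^{-1}b^{-1}$. A group is \emph{acyclic} if it has the integral homology of a point.

If a group $A$ acts on $S^2$, with set of global fixed points $\Fix(A)$, then an \emph{$A$-domain} is a component of $S^2\setminus\Fix(A)$. We call a group \emph{non-circular} if all its actions on the circle are trivial. Non-circular groups and acyclic groups are perfect, so their actions on $S^2$ preserve orientation.

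Brown and Kister \cite{BK} proved that an orientation preserving homeomorphism $f$ of $S^2$ preserves each component of $S^2\setminus\Fix(f)$. It follows that for such $f$
\begin{equation}\label{eq:BK}
\text{if $W\subseteq S^2$ is connected and open and $\partial W\subseteq\Fix(f)$ then $fW=W$.}
\end{equation}
Indeed $f$ permutes the components of $S^2\setminus\partial W$, and $W$ either contains a fixed point or is a component of $S^2\setminus\Fix(f)$.

\begin{lem}\label{lem:nest}
Let $A$ and $B$ be commuting subgroups of a group acting on $S^2$, with $B$ non-circular. Then:
\begin{enumerate}
\item \label{nest:bdry} If a $B$-invariant connected open set $W$ meets $\Fix(B)$ then $\partial W\subseteq\Fix(B)$.
\item \label{nest:nest} If an $A$-domain meets a $B$-domain then one contains the other.
\item \label{nest:max} If an $A$-domain $W$ is not properly contained in a $B$-domain then $\partial W\subseteq\Fix(B)$.
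\end{enumerate}
\end{lem}
\begin{proof}
We take the points in order.
\begin{enumerate}
\item We first show that $B$ preserves each component of $S^2\setminus W$. If there are at most two this holds because $B$ is perfect. Otherwise $W$ has a complete hyperbolic metric for which every lift of every homeomorphism of $W$ extends to a homeomorphism of the closed Poincar\'e disc \cite{CC}. The fixed point lets us lift the action of $B$ to the universal cover. The resulting action on the circle at infinity is trivial, so the lifts commute with the deck transformations. Hence $B$ acts trivially on $H_1(W;\Zz/2)$. By Alexander duality each element of $B$ sends each clopen subset of $S^2\setminus W$ to itself or to its complement. Since $B$ is perfect it preserves each clopen subset, and so each component.

Let $C$ be a component with more than one point. Then $S^2\setminus C$ is an invariant open disc, and $B$ acts on its circle of prime ends (see \cite{MatherPE}). This action is trivial, so $B$ fixes every accessible point of $\partial C$. These points are dense in $\partial C$. Thus $B$ fixes $\partial C$ pointwise for every component $C$, and these sets cover $\partial W$.

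\item Suppose the $A$-domain $W$ meets the $B$-domain $W'$ and is not contained in it. Then $W$ meets $\partial W'\subseteq\Fix(B)$. Since $B$ permutes the $A$-domains it preserves $W$. By Point \ref{nest:bdry} the connected set $W'$ misses $\partial W$, so $W'\subseteq W$.

\item A $B$-domain meeting $\partial W$ would meet $W$ without being contained in it. By Point \ref{nest:nest} it would properly contain $W$. \qedhere
\end{enumerate}
\end{proof}

We next produce fixed points by an argument of Borsuk--Ulam type. Let $\Sigma_1$ be the real projective line, with tautological line bundle $\ell_1$. Let $\Sigma_{i+1}$ be the projectivisation of $\ell_i\oplus\Rr$, with tautological line bundle $\ell_{i+1}$. By the projective bundle theorem the classes $x_i=w_1(\ell_i)$ satisfy $x_{i+1}^2=x_{i+1}x_i$, and so $x_9^9=x_9x_8\cdots x_1\neq0$.

Fix $\Gamma:=\pi_1(\Sigma_9)$ and $w:=x_9$, which we also view as a homomorphism $\Gamma\to\Zz/2$. Since $\Sigma_9$ is an iterated circle bundle it is aspherical and $\Gamma$ is poly-$\Zz$. In particular $\Gamma$ is left-orderable.

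\begin{lem}\label{lem:BU}
Let $L$ be an acyclic group that contains $\Gamma$ and acts on $S^2$. Let $B$ be a group in which every finite set lies in the commutator subgroup of a $2$-generator subgroup. Let $h\mapsto h_+$ and $h\mapsto h_-$ be homomorphisms from $B$ to $L$ with commuting images $B_+$ and $B_-$. Assume that for $\gamma\in\Gamma$ the conjugate $\gamma h_\pm\gamma^{-1}$ is $h_\pm$ if $w(\gamma)=0$ and is $h_\mp$ otherwise. Then $B_+$ has a fixed point in every non-empty connected open set $\Omega$ with $\partial\Omega\subseteq\Fix(L)$.
\end{lem}
\begin{proof}
All coefficients are in $\Zz/2$. For an $L$-space $Y$ write $Y_L$ and $Y_\Gamma$ for the Borel constructions, the latter taken over $\Sigma_9$. If $L$ acts trivially on $H_*(Y)$ then the Serre spectral sequence shows that $H^*(Y_L)\to H^*(Y)$ is an isomorphism. We use this twice.

By \eqref{eq:BK} the group $L$ preserves $\Omega$. Each component of $S^2\setminus\Omega$ meets $\partial\Omega$, so is preserved too. By Alexander duality $L$ acts trivially on $H_*(\Omega)$. Therefore $H^*(\Omega_\Gamma)\to H^*(\Omega)$ is onto, the spectral sequence of $\Omega_\Gamma\to\Sigma_9$ collapses, and $w^9$ is non-zero on $\Omega_\Gamma$. Fix a compact set $Z\subseteq\Omega_\Gamma$ carrying a cycle on which $w^9$ is non-zero.

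The space $C$ of unordered pairs of distinct points of $S^2$ is homotopy equivalent to the projective plane, so $H^3(C_L)=0$. For $h\in B$ let $N(h)$ be the $\Gamma$-invariant open set of those $x\in\Omega$ with $h_+x\neq h_-x$. The equivariant map $x\mapsto\{h_+x,h_-x\}$ induces a map $N(h)_\Gamma\to C_L$. It pulls the class of the double cover by ordered pairs back to $w$. Hence $w^3$ vanishes on $N(h)_\Gamma$.

Let $F\subseteq B$ be finite and choose $A=\An{g,h}$ with $F\subseteq[A,A]$. The class $w^9$ vanishes on the union of $N(g)_\Gamma$, $N(h)_\Gamma$ and $N(gh)_\Gamma$, so these sets do not cover $Z$. If $x\in\Omega$ lies in none of $N(g)$, $N(h)$ and $N(gh)$ then
\[
(gh)_-x=g_+h_+x=g_+h_-x=h_-g_+x=(hg)_-x.
\]
The subgroup $\{a\in A\mid a_-x=x\}$ is normal in $A$, because $g_-g_+^{-1}$ and $h_-h_+^{-1}$ fix $x$. It contains $(hg)^{-1}gh$, so it contains $F$. The same holds with the signs exchanged. Thus $Z$ meets the closed set $(\Omega\cap\Fix(F_+\cup F_-))_\Gamma$ for every finite $F$. By compactness these sets have a common point.
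\end{proof}

We also need some embedding constructions. Given a closed Euclidean ball and a larger concentric one, there is a homeomorphism $u$, supported in the larger, under whose powers the images of the smaller are disjoint and have diameters tending to zero. So a faithful action of a group $A$ supported in the smaller ball extends to a faithful action, supported in the larger, of the unrestricted wreath product $A\Wr\Zz=A^{\Zz}\rtimes\An{u}$. Here $A$ is identified with coordinate $0$. In particular $\HN$ contains a countable direct product of copies of itself.

The following is a form of the embedding of Neumann and Neumann \cite{NN}. If $A=\{a_1,a_2,\dots\}$ let $f\in A^{\Zz}$ have value $a_i$ at $2^i$ and be trivial elsewhere, and put $A^\sharp:=\An{f,u}$. For $i\neq j$ the supports of the shifts of $f$ by $-2^i$ and $-2^j$ meet at most in $0$, so the commutator of these shifts is $[a_i,a_j]$. Therefore
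\begin{equation}\label{eq:NN}
[A,A]\leq[A^\sharp,A^\sharp].
\end{equation}

The next construction follows Mather \cite{Mather}. For a countable group $Q$ put $Q_0:=Q$. For $a\in Q_k$ let $\varphi(a)\in Q_k^{\Zz}$ have value $a$ at the non-negative coordinates and be trivial at the others. Let $Q_{k+1}\leq Q_k\Wr\Zz$ be generated by $\varphi(Q_k)$ and the shift $u_k$. It contains $Q_k$ because $a=[\varphi(a),u_k]$. Put $L(Q):=\bigcup_kQ_k$ and $Q^*:=L(Q)^\sharp$. Since $L(Q)$ is perfect we have $Q\leq L(Q)\leq Q^*$.

\begin{lem}\label{lem:hull}
Let $Q$ be a countable group. If $Q$ embeds in $\HN$ then so does $Q^*$. If $L(Q)$ acts faithfully on a surface of finite type then $Q$ acts faithfully on $S^2$.
\end{lem}
\begin{proof}
For the first claim extend the action of $Q$ successively to the groups $Q_k$, using an increasing bounded sequence of concentric balls, and then once more to $Q^*$.

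The identity $a=[\varphi(a),u_k]$ says that $L=L(Q)$ is binate, and binate groups are acyclic \cite{Berrick}. In a finite quotient of $L$ some positive power of $u_k$ is trivial, so the image of $Q_k$ is abelian. As $L$ is perfect it has no non-trivial finite quotient.

Let $L$ act faithfully on a surface $M$ of finite type. Passing to the interior, and if necessary to the orientation cover, we may assume $M$ is orientable and without boundary. Then $\operatorname{Out}(\pi_1M)$ is residually finite \cite{Grossman}, so $L$ has trivial image in it. Hence the lifts of elements of $L$ to the universal cover that commute with the deck group form a central extension of $L$. This splits because $L$ is acyclic. So $L$ acts faithfully on $\Rr^2$ or $S^2$, and in either case on $S^2$.
\end{proof}

Our last tool is a version of Denjoy's blow-up.

\begin{lem}\label{lem:blow}
Let a countable group $Q$ act on $I^2$, fixing the boundary pointwise. Let $p$ be an interior point such that each element of the stabiliser $Q_p$ is the identity near $p$. Then for every homomorphism $\chi:Q_p\to\HD$ there is a homomorphism $Q\to\HD$ that kills no element of $Q_p\setminus\ker\chi$.
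\end{lem}
\begin{proof}
Let $\kappa:B\to I^2$ be a map from a closed disc that collapses an interior round disc $\Delta$ to $p$ and is otherwise a homeomorphism. Let $Q_p$ act on $B$, by $\chi$ on $\Delta$ and through $\kappa$ elsewhere. Put
\[
Z:=\{(y,z)\in I^2\times B^Q\mid q\kappa(z_q)=y\text{ and }z_{qh}=h^{-1}z_q\text{ for all }q\in Q,\ h\in Q_p\}.
\]
An element $r\in Q$ acts on $Z$ by $(y,z)\mapsto(ry,(z_{r^{-1}q})_q)$, and $Q_p$ acts on the fibre over $p$ by $\chi$.

Retaining the coordinates in finitely many cosets of $Q_p$ gives a closed disc, obtained from $I^2$ by replacing finitely many points by discs. So $Z$ is an inverse limit of discs in which each bonding map collapses an interior disc. Such a map is a uniform limit of homeomorphisms. By Brown's theorem \cite{Brown}, an inverse limit of copies of a compact metric space under uniform limits of homeomorphisms is homeomorphic to that space. Hence $Z$ is a disc. The map $Z\to I^2$ has connected fibres, so the preimage of $\partial I^2$ is a simple closed curve with connected complement. It is therefore the boundary of $Z$, and $Q$ fixes it pointwise.
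\end{proof}

\section{A Rigid Group of Periodic Homeomorphisms}\label{sec:rigid}

Fix $n\geq2$ and $X:=\Rr^n/\Zz^n$. A homeomorphism of $\Rr^n$ is \emph{periodic} if it commutes with $\Zz^n$. Periodic homeomorphisms act on $X$. They move points a bounded distance, so radial compactification embeds the group of all of them in $\HN$, as in \cite{Hyde}.

In this section a \emph{ball} is an open metric ball in $X$ with rational centre and rational radius less than $1/4$. For a ball $V$ let $\Hh_V$ be the group of periodic homeomorphisms supported over a compact subset of $V$. It is isomorphic to the group of compactly supported homeomorphisms of $\Rr^n$. For an open set $O\subseteq X$ let $\Hh_O$ be generated by the $\Hh_V$ with $V\subseteq O$.

We use the smooth fragmentation lemma \cite[Chapter 2]{Banyaga}. It says that the endpoint of a smooth periodic isotopy from the identity, supported over a compact subset of $O$, is a product of elements of groups $\Hh_V$ with $V\subseteq O$ as small as we please.

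Being countable and left-orderable, $\Gamma$ has an order preserving action on $[0,1]$ with an open interval $J$ whose translates by distinct elements are disjoint. Extend this by the identity to $\Rr$ and let $\Gamma$ act diagonally on $\Rr^n$. The translates of $J^n$ are disjoint and their diameters tend to zero. Fix a ball $V_*$. By radial compactification we transfer this action to a closed round ball $Z_*\subset V_*$, and so regard $\Gamma$ as a subgroup of $\Hh_{V_*}$.

Fix balls $D\subset D'$ inside the image of $J^n$ and an element $k\in\Hh_{D'}$ with $kD\cap D=\emptyset$. For $h\in\Hh_D$ define elements of $\Hh_{V_*}$ by
\[
h_+:=\prod_{w(\gamma)=0}\gamma h\gamma^{-1}\qquad\text{and}\qquad h_-:=\prod_{w(\gamma)=1}\gamma h\gamma^{-1}.
\]
These are homeomorphisms because the supports of the factors are disjoint and shrink.

For $G\leq\Hh_X$ put $G_V:=G\cap\Hh_V$, and let $G_O$ be generated by the $G_V$ with $V\subseteq O$.

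\begin{lem}\label{lem:G}
Every countable subset of $\Hh_X$ lies in a countable group $G\leq\Hh_X$ such that:
\begin{enumerate}
\item \label{G:frag} $G=G_X$, and if $O$ is a union of open sets $O_i$ then the groups $G_{O_i}$ generate $G_O$.
\item \label{G:alg} For each ball $V$ the group $G_V$ is simple, acyclic and not left-orderable, and each of its finite subsets lies in the commutator subgroup of a $2$-generator subgroup of $G_V$.
\item \label{G:comp} For balls $V_0\subseteq V$ and compact sets $Z_0\subset V_0$ and $Z\subset V$ there is $c\in G_{V\setminus Z_0}$ with $cZ\subset V_0$.
\item \label{G:diag} $G$ contains $\Gamma$ and $k$, and contains $h_+$ and $h_-$ for every $h\in G_D$.
\end{enumerate}
\end{lem}
\begin{proof}
The group $\Hh_X$ has all four properties. For Point \ref{G:comp} use the flow of a radial vector field, cut off near $Z_0$ and near $\partial V$. Such flows conjugate any element of $\Hh_V$ to one of arbitrarily small support, so Point \ref{G:frag} follows from smooth fragmentation. The group $\Hh_V$ is simple \cite{Anderson,Fisher} and acyclic \cite{Mather}. It contains Hyde's finitely generated non-left-orderable group \cite{Hyde}. The last part of Point \ref{G:alg} follows from \eqref{eq:NN}, since $\Hh_V$ is perfect.

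For a countable subgroup, the four points follow from countably many demands, each of which is met by adjoining finitely many elements of $\Hh_X$. For Point \ref{G:frag} we demand that each element factors into elements of the groups $G_V$, and that for each $m$ each element of $G_V$ factors over balls in $V$ of diameter less than $1/m$. This suffices because supports are compact. For Point \ref{G:alg} we adjoin conjugators witnessing simplicity, the entries of a chain bounding each given cycle in the bar complex, a copy of Hyde's group, and the required pairs of generators. For Point \ref{G:comp} it suffices to treat closures of balls. We meet all the demands, repeat for the group so generated, and take the union of the resulting sequence.
\end{proof}

Fix such a group $G$. By Point \ref{G:frag} we have $gG_Og^{-1}=G_{gO}$ for $g\in G$. By Point \ref{G:comp} every orbit of $G_V$ in $V$ is dense in $V$, and hence every orbit of $G$ is dense in $X$.

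Each $G_V$ is non-circular. Indeed a non-trivial action on the circle would be faithful and orientation preserving, by simplicity. It would lift to the line, by acyclicity, and make $G_V$ left-orderable. Fix
\[
P:=\{h_+\mid h\in G_D\}.
\]
This group is isomorphic to $G_D$, so it is non-circular.

\begin{lem}\label{lem:P}
The group $P$ has the following properties.
\begin{enumerate}
\item \label{P:gen} For every open $O\subseteq X$ and $q\in O$ there are an open set $O'$ with $q\in O'\subseteq O$ and two $G$-conjugates of $P$ that lie in $G_O$ and generate a group containing $G_{O'}$.
\item \label{P:fix} If a group $K\geq G$ acts on $S^2$ then every $K$-conjugate of $P$ has a fixed point in every $K$-domain.
\end{enumerate}
\end{lem}
\begin{proof}
For $a,b\in G_D$ we have $[a_+,k]=a\cdot ka^{-1}k^{-1}$ and so $[[a_+,k],b_+]=[a,b]$. Since $G_D$ is perfect, $\An{P,kPk^{-1}}$ contains $G_D$. Choose a ball $V$ with $q\in V\subseteq O$. Density of orbits and Point \ref{G:comp} of Lemma \ref{lem:G} give $g\in G$ with $gZ_*\subset V$. Composing with an element of $G_V$ we may assume $q\in gD$. Conjugating by $g$ proves Point \ref{P:gen}, with $O'=gD$.

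Lemma \ref{lem:BU}, with $L=G_{V_*}$ and $B=G_D$, shows that $P$ has a fixed point in every $K$-domain. Point \ref{P:fix} follows because $K$ permutes its domains.
\end{proof}

\begin{thm}\label{thm:rigid}
Let $G$ act non-trivially on $S^2$ and let $\Omega$ be a $G$-domain. Then $n=2$, and there are a subgroup $\Lambda\leq\Zz^2$ of rank at most one and a continuous $G$-equivariant map
\[
\hat\pi:\Omega\to\Rr^2/\Lambda
\]
under which every non-empty connected open set has non-empty connected preimage. Every homeomorphism of $S^2$ that commutes with the action and preserves $\Omega$ is carried by $\hat\pi$ to translation by a unique element of $\Zz^2/\Lambda$.
\end{thm}
\begin{proof}
By \eqref{eq:BK} the set $\Omega$ is $G$-invariant. For an open set $O\subseteq X$, a \emph{cell over $O$} is a proper subset $W$ of $\Omega$ such that $W$ is an $A$-domain for some non-circular $A\leq G_O$, and $G_{X\setminus\overline O}$ fixes $\partial W$ pointwise.

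\medskip
\emph{Step 1. Cells over open sets with disjoint closures are disjoint.}
Let $W$ and $W'$ be cells over such sets $O$ and $O'$, belonging to groups $A$ and $A'$. These groups commute. If the cells meet then by Lemma \ref{lem:nest} we may assume $W\subseteq W'$. Since $A'$ fixes $\partial W$ we get $W=W'$. Now $\partial W$ is fixed by $G_{X\setminus\overline O}$ and $G_{X\setminus\overline{O'}}$, which generate $G$. So $W=\Omega$, a contradiction.

\medskip
\emph{Step 2. Every $x\in\Omega$ lies in cells over sets of arbitrarily small diameter.}
Let $\varepsilon>0$. By Lemma \ref{lem:P} there are finitely many open sets $O_i'\subseteq O_i$ of diameter less than $\varepsilon$, with the $O'_i$ covering $X$, and for each $i$ two conjugates of $P$ in $G_{O_i}$ generating a group that contains $G_{O'_i}$. These conjugates generate $G$, so one of them moves $x$. Among their finitely many domains containing $x$ choose a maximal one, $W$, belonging to $A\leq G_{O_i}$. By Point \ref{P:fix} of Lemma \ref{lem:P} we have $W\neq\Omega$.

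Let $O$ be the union of those $O_j$ that meet $O_i$. If $O_j$ misses $O_i$ then Point \ref{nest:max} of Lemma \ref{lem:nest} shows that the two chosen conjugates in $G_{O_j}$ fix $\partial W$, and so $G_{O'_j}$ does. These sets $O'_j$ cover $X\setminus\overline O$. Hence $W$ is a cell over $O$, which has diameter at most $3\varepsilon$.

\medskip
By these two steps there is, for each $x\in\Omega$, a unique point $\pi(x)\in X$ that lies in $\overline O$ whenever $x$ lies in a cell over $O$. Cells are open, so $\pi$ is continuous. An element $g\in G$ takes cells over $O$ to cells over $gO$, so $\pi$ is equivariant. In particular $\pi(\Omega)$ is dense. A homeomorphism $z$ that commutes with the action and preserves $\Omega$ takes cells over $O$ to cells over $O$, so $\pi z=\pi$.

\medskip
\emph{Step 3. Let $V_0\subseteq V$ be balls. Then:}
\begin{enumerate}
\item[(a)] \emph{If $\pi(x)=q\in V$ and $g\in G_{X\setminus\{q\}}$ then $x$ and $gx$ lie in the same component of $\pi^{-1}(V)$.}
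\item[(b)] \emph{The group $G_V$ preserves each component of $\pi^{-1}(V)$.}
\item[(c)] \emph{Each component of $\pi^{-1}(V)$ contains exactly one component of $\pi^{-1}(V_0)$.}
\end{enumerate}
For (a) choose a cell $W\ni x$ over a set $O$ so small that $\overline O\subset V$ and $g\in G_{X\setminus\overline O}$. Then $W\subseteq\pi^{-1}(V)$, and $gW=W$ by \eqref{eq:BK}.

For (b) let $W$ be a component and $g\in G_V$. Choose a ball $V'$ with $\overline{V'}\subset V$ and $g\in G_{V'}$. If $\pi(W)\subseteq\overline{V'}$ then $W$ is clopen in $\Omega$, contradicting the density of $\pi(\Omega)$. So $\pi(x)\notin V'$ for some $x\in W$, and (a) gives $gW=W$.

For (c) suppose first that $g\in G_V$ and that $q=\pi(x)$ and $gq$ both lie in $V_0$. Choose $c\in G_{V\setminus\{q,gq\}}$ taking the support of $g$ into $V_0$. Then
\[
g=(cgc^{-1})\cdot c\cdot(g^{-1}c^{-1}g).
\]
The first factor lies in $G_{V_0}$ and the other two lie in $G_{V\setminus\{q\}}$. By (a) and (b) the points $x$ and $gx$ lie in the same component of $\pi^{-1}(V_0)$.

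Now let $W$ be a component of $\pi^{-1}(V)$. For $y\in W$ choose $g\in G_V$ with $\pi(gy)\in V_0$, and assign to $y$ the component of $\pi^{-1}(V_0)$ containing $gy$. This component lies in $W$ by (b), and we have just shown that it does not depend on $g$. The assignment is locally constant, and so constant. If $\pi(y)\in V_0$ we may take $g$ to be the identity. This proves (c).

\medskip
\emph{Step 4. Construction of $\hat\pi$.}
Let $\hat X$ be the set of pairs consisting of a point $q\in X$ and a choice, compatible with inclusions, of a component of $\pi^{-1}(V)$ for every ball $V\ni q$. By (c) this is a covering space of $X$ whose sheets over a ball $V$ correspond to the components of $\pi^{-1}(V)$. Choosing the components that contain $x$ lifts $\pi$ to a continuous map $\hat\pi:\Omega\to\hat X$, and the preimage of a sheet is the corresponding component. The sheets form a basis, so non-empty connected open sets have non-empty connected preimages. In particular $\hat\pi$ has dense image. Thus $\hat X$ is connected, and $\hat X=\Rr^n/\Lambda$ for some $\Lambda\leq\Zz^n$.

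The action of $G$ permutes the components of preimages of open sets, so it induces an action on $\hat X$ covering the action on $X$. By (b) the group $G_V$ preserves each sheet over $V$, and by (a) it fixes all other points. So this is the action that comes from $\Rr^n$. Similarly a homeomorphism $z$ of $\Omega$ with $\pi z=\pi$ induces a deck transformation of $\hat X$, which is unique because $\hat\pi$ has dense image.

Finally suppose $n\geq3$, or $n=2$ and $\Lambda$ has rank two. Then the complete graph $K_5$ embeds in $\hat X$. Thicken its vertices and edges to connected open sets, two of which meet exactly when they come from an incident vertex and edge. Their preimages are connected open subsets of $S^2$ with the same pattern of intersections. Choose in each vertex set a polygonal tree meeting the four incident edge sets, and join the trees by arcs in the edge sets. This gives a planar graph with a $K_5$ minor, which is impossible.
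\end{proof}

\begin{proof}[Proof of Point \ref{two:ball} of Theorem \ref{thm:two}]
Take $n=3$. Then $G$ embeds in $\HB$, and by Theorem \ref{thm:rigid} all its actions on $S^2$ are trivial. By Lemma \ref{lem:hull} the group $G^*$ is as required.
\end{proof}

\section{Groups of Homeomorphisms of the Disc}\label{sec:disc}

From now on $n=2$. Fix the translation $t:(x,y)\mapsto(x+1/2,y)$. For $j\in\Zz/16$ consider the arcs
\[
I_j:=\left[\tfrac{2j}{32},\tfrac{2j+1}{32}\right]\qquad\text{and}\qquad J_j:=\left(\tfrac{2j-1}{32},\tfrac{2j+6}{32}\right)
\]
of $\Rr/\Zz$, and the vertical strip $S_j:=J_j\times\Rr/\Zz$. Choose a diffeomorphism of $\Rr/\Zz$, compactly supported in $J_j$, that is the identity on $I_j$ and translates $I_{j+2}$ onto $I_{j+1}$. Applying it to the first coordinate defines $g_j\in\Hh_{S_j}$.

Fix $G$ as in Lemma \ref{lem:G} with $t\in G$ and $g_j\in G_{S_j}$ for all $j$, and such that the same holds with the two coordinates exchanged. In particular $G$ contains $\Zz^2$.

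Let $E$ be a countable torsion-free abelian group with a chosen element $b\neq0$. We shall enlarge $G$ so that its central subgroup $\Zz^2$ grows to $E^2$. Put
\[
R:=(\Rr\oplus E)/\An{(1,-b)}.
\]
This group contains $\Rr$ and $E$, with $1$ identified with $b$. We write $x\mapsto\bar x$ for the quotient map $R\to R/E=\Rr/\Zz$. The group $G$ acts on the set $Y:=R^2$ by $g(p+a)=g(p)+a$ for $p\in\Rr^2$ and $a\in E^2$.

A \emph{profile} is a family of homomorphisms $\psi_s:E\to R$, for $s\in[0,1]$, such that $\psi_0=0$, $\psi_1$ is the inclusion, and for each $s$ either $\psi_s$ or $\psi_s-\psi_1$ is real valued. No continuity is required. Given a profile define $f_{j,e}:\Rr/\Zz\to R$, for $e\in E$, by
\[
f_{j,e}\left(\tfrac{2j+s}{32}\right):=
\begin{cases}
\psi_s(e)&\text{if }0\leq s\leq1,\\
e&\text{if }1\leq s\leq2,\\
e-\psi_{s-2}(e)&\text{if }2\leq s\leq3,\\
0&\text{if }3\leq s\leq32.
\end{cases}
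\]
Define shears of $Y$ by
\[
m_{j,e}:(x,y)\mapsto(x,y+f_{j,e}(\bar x))\qquad\text{and}\qquad m'_{j,e}:(x,y)\mapsto(x+f_{j,e}(\bar y),y).
\]
Take the disjoint union of one copy of $Y$ for each profile. Let $Q(E)$ be the group of permutations of this union generated by $G$ and all the $m_{j,e}$ and $m'_{j,e}$.

Since $\sum_jf_{j,e}=e$, the product $\prod_jm_{j,e}$ is translation by $(0,e)$. So $Q(E)$ contains the group $E^2$ of translations, which is central. Since $f_{j,e}\circ g_j=f_{j,e}+f_{j+1,e}$ we also have
\begin{equation}\label{eq:shear}
m_{j+1,e}=(m_{j,e}^{-1}\,g_j^{-1}\,m_{j,e})\,g_j.
\end{equation}

If $b\in E_0\leq E$ then $Q(E_0)$ is the subgroup of $Q(E)$ on the corresponding generators. Indeed the set $Y$ for $E$ is a union of $E^2$-translates of the set for $E_0$. Also the profiles for $E_0$ are exactly the restrictions of profiles for $E$, because real valued homomorphisms extend.

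\begin{lem}\label{lem:obstruct}
If $Q(E)$ acts faithfully on $S^2$ then there is a homomorphism $\tau:E\to\Zz$ with $\tau(b)\neq0$.
\end{lem}
\begin{proof}
Fix $e\in E$ and let $K$ be generated by $G$ and the sixteen shears $m_{j,e}$. We first show $\Fix(t)=\Fix(K)$.

By Lemma \ref{lem:P} and compactness, $G$ is generated by finitely many conjugates of $P$, each supported over a vertical strip of width less than $1/4$. Likewise $g_j$ lies in the group generated by finitely many conjugates of $P$ contained in $G_{S_j}$. Let $\mathcal P$ consist of the former groups, the groups $m_{j,e}^{-1}Am_{j,e}$ for $A$ among the latter, and the conjugates of all these by $t$. By \eqref{eq:shear} the members of $\mathcal P$ generate $K$, which is therefore perfect. Since $t^2$ is central, conjugation by $t$ permutes $\mathcal P$.

Each member of $\mathcal P$ is supported over a vertical strip of width less than $1/4$. So for $A\in\mathcal P$ the groups $A$ and $tAt^{-1}$ commute, and every member of $\mathcal P$ commutes with at least one of them.

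Suppose $t$ fixes a point $x\notin\Fix(K)$. Among the domains of members of $\mathcal P$ that contain $x$ choose a maximal one, $W$, belonging to $A$. Then $tW$ is also maximal among these domains, and belongs to $tAt^{-1}$. By Point \ref{nest:nest} of Lemma \ref{lem:nest} we have $tW=W$. By Point \ref{nest:max}, applied to $A$ or to $tAt^{-1}$, every member of $\mathcal P$ fixes $\partial W$. So $W$ is a $K$-domain in which $A$ has no fixed point. This contradicts Lemma \ref{lem:P}.

Thus $K$ fixes $\Fix(G)$ pointwise. Let $\Omega$ be a $G$-domain. By \eqref{eq:BK} the translation by $(0,e)$ preserves $\Omega$, and by symmetry so does the translation by $(e,0)$. Theorem \ref{thm:rigid} now gives a homomorphism $E^2\to\Zz^2/\Lambda$ that restricts to the quotient map on $\Zz^2=\An{b}^2$. Since $\Lambda$ has rank at most one we may compose with a surjection onto $\Zz$. The composite is non-zero on $(b,0)$ or on $(0,b)$.
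\end{proof}

\begin{lem}\label{lem:embed}
If there is a homomorphism $\tau:E\to\Zz$ with $\tau(b)=1$ then $Q(E)$ embeds in $\HD$.
\end{lem}
\begin{proof}
Since $\HD$ contains a countable product of copies of itself, it suffices to find for each non-identity $q\in Q(E)$ a homomorphism to $\HD$ that does not kill $q$. Extend $\tau$ to a homomorphism $R\to\Rr$ that is the identity on $\Rr$. Then $Y=\Rr^2\oplus A$, where $A:=(\ker\tau)^2\leq E^2$.

Write $q$ as a word in the generators, and choose a profile $\psi$ and a point $y$, in the corresponding copy of $Y$, that $q$ moves. Applying the letters of the word to $y$ uses $\psi_s$ for only finitely many parameters $s$. Add $0$ and $1$ to these. By changing $\psi$ at the other parameters we may assume that $\psi$ is constant near each listed parameter and that $s\mapsto\tau\psi_s(e)$ is continuous for every $e$. To arrange the latter, use real valued homomorphisms, interpolated linearly, on the remaining intervals. The point $y$ is still moved.

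The functions $\tau f_{j,e}$ are now continuous. So each $r\in Q(E)$ acts on this copy of $Y$ by
\[
(p,a)\mapsto(\tilde r(p),a+c(r,p)),
\]
where $r\mapsto\tilde r$ is an action by periodic homeomorphisms and $c$ is an $A$-valued cocycle. Radial compactification turns this action into a homomorphism to $\HD$. If $\tilde q$ is not the identity we are done.

Otherwise $c(q,\cdot)$ is non-zero at the $\Rr^2$-coordinate of $y$, and by the choice of $\psi$ it is constant near that point. By the Baire category theorem there is a point $p$ with $c(q,p)\neq0$ that lies in none of the nowhere dense sets $\partial\Fix(\tilde r)$. Each element of the stabiliser of $p$ is then the identity near $p$, and $c(\cdot,p)$ is a homomorphism on this stabiliser. Compose it with a homomorphism $A\to\Rr$ that does not kill $c(q,p)$, and then with a faithful flow $\Rr\to\HD$. Lemma \ref{lem:blow} gives the required homomorphism.
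\end{proof}

\begin{proof}[Proof of Point \ref{two:local} of Theorem \ref{thm:two}]
In the rational vector space with basis $b,x_1,x_2,\dots$ let $E$ be generated by $b$ and the elements $x_i/3^j$ and $(b-x_i)/2^i$ for $i,j\geq1$. A homomorphism $E\to\Zz$ kills each $x_i$, and therefore kills $b$. By Lemmas \ref{lem:obstruct} and \ref{lem:hull} the group $L(Q(E))$ acts faithfully on no surface of finite type.

Each of its finitely generated subgroups lies in $L(Q(E_0))$, where $E_0$ is generated by $b$ and the listed elements with $i,j\leq N$, for some $N$. Put $\tau(b)=1$, and choose $\tau(x_i)$ divisible by $3^N$ and congruent to $1$ modulo $2^i$. Then $\tau$ is integer valued on $E_0$. By Lemmas \ref{lem:embed} and \ref{lem:hull} the group $L(Q(E_0))$ embeds in $\HD$.
\end{proof}

A \emph{tree} is a non-empty set of finite sequences of non-negative integers that is closed under taking initial segments.

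\begin{thm}\label{thm:trees}
There is a Borel map $T\mapsto H_T$ from trees to marked groups with the following properties. If $T$ has an infinite branch then $H_T$ embeds in $\HD$. Otherwise $H_T$ does not act faithfully on any surface of finite type.
\end{thm}
\begin{proof}
Prefixing $0$ to every sequence, and retaining the empty sequence, we may assume that all non-empty sequences in $T$ begin with $0$. Say that a sequence \emph{dominates} another of the same length if it is at least as large in every term. Let $T'$ be the tree of sequences that dominate a member of $T$. By K\H{o}nig's lemma, if $T'$ has an infinite branch then so does $T$.

Take the rational vector space with basis $(x_s)_{s\in T'}$, and put $x_s:=0$ for $s\notin T'$. Let $p_s$ be $2$ or $3$ according as the length $|s|$ is even or odd, and write $si$ for $s$ followed by $i$. Let $E_T$ be generated by all the elements
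\[
x_s\qquad\text{and}\qquad(x_s-x_{si})/p_s^{\,i}.
\]
Put $b:=x_\emptyset$ and $H_T:=Q(E_T)^*$.

The relations among finitely many of the listed generators of $E_T$ are determined by finitely many facts about membership of $T$. Since $Q(E_0)\leq Q(E_T)$ whenever $b\in E_0\leq E_T$, the same is true of the triviality of any given word in the generators of $Q(E_T)$. Enumerate $L(Q(E_T))$ by a list of formal words that does not depend on $T$. In each wreath product used to form $H_T$, a word is trivial exactly when its total shift is zero and countably many words from the previous group are trivial. So $T\mapsto H_T$ is Borel.

Suppose $H_T$ acts faithfully on a surface of finite type. By Lemmas \ref{lem:hull} and \ref{lem:obstruct} there is $\tau:E_T\to\Zz$ with $\tau(x_\emptyset)\neq0$. If $\tau(x_s)\neq0$ then $\tau(x_{si})\neq0$ for some $i$, since otherwise every power of $p_s$ would divide $\tau(x_s)$. Hence $T'$ has an infinite branch, and so does $T$.

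Conversely let $v=(v_0,v_1,\dots)$ be an infinite branch of $T$, so that $v_0=0$. Put $\tau(x_s):=0$ unless $s$ dominates an initial segment of $v$. For the remaining $s$, all of which lie in $T'$, we define $\tau(x_s)$ recursively so that it is divisible by $p_s^{v_{|s|}}$. Start with $\tau(x_\emptyset):=1$. For $i\geq v_{|s|}$ use the Chinese remainder theorem to choose $\tau(x_{si})$ with
\[
\tau(x_{si})\equiv\tau(x_s)\pmod{p_s^{\,i}}\qquad\text{and}\qquad\tau(x_{si})\equiv0\pmod{p_{si}^{\,v_{|s|+1}}}.
\]
For $i<v_{|s|}$ the first congruence also holds, because both sides are divisible by $p_s^{\,i}$. Thus the linear extension of $\tau$ is integer valued on $E_T$, and $\tau(b)=1$. By Lemmas \ref{lem:embed} and \ref{lem:hull} the group $H_T$ embeds in $\HD$.
\end{proof}

\end{document}
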